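\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\hg}{\widehat{\mathfrak{g}}}
\newcommand{\hh}{\widehat{\mathfrak{h}}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title[The CDSW conjecture for periodically graded Lie algebras]
{The Cachazo-Douglas-Seiberg-Witten conjecture for periodically graded Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The conjecture of Cachazo, Douglas, Seiberg, and Witten, now known case by case,
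describes the invariants of two odd supercommuting elements of a simple Lie algebra.
We determine the analogous algebra of invariants for every automorphism of finite order,
by an argument independent of the type. For involutions this gives the nilpotency order
left open by Kumar, and the answer differs from the conjectured one.
We also prove Etingof's three conjectures refining the original one.
\end{abstract}

\maketitle

\section{The CDSW conjecture and its graded version}

Fix a finite dimensional complex simple Lie algebra $\g$. Write $g$ for its dual
Coxeter number, and $(\,,)$ for the invariant form in which long roots have square length $2$.
An automorphism $\sigma$ of $\g$ of finite order $m$ defines a grading
$\g=\bigoplus_{j\in\ZZ/m}\g_j$, where $\sigma$ acts on $\g_j$ by $e^{2\pi ij/m}$.

Take odd variables $X\in\Pi\g_1$ and $Y\in\Pi\g_{-1}$. The functions of $X,Y$ form the
bigraded algebra $R=\wedge(\g_1^*\oplus\g_{-1}^*)$. We view $X$ and $Y$ as odd elements of
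the Lie superalgebra $R\otimes\g$, write $\{\,,\}$ for the bracket of two odd elements, and
extend the form $R$-linearly. Let $A$ be the quotient of $R$ by the relations
$$
\{X,X\}=\{X,Y\}=\{Y,Y\}=0,
$$
and put $S=(X,Y)$. The problem is to find the algebra of invariants $A^{\g_0}$.

For $\sigma=1$, the conjecture of [CDSW,W] says that $A^\g=\CC[S]/(S^g)$. It was established
for classical $\g$ in [CDSW,W] (see also [E]), and for $G_2$ by Etingof and Kac [EK].
Kumar [Ku1] proved uniformly that $S$ generates $A^\g$. Cederwall and Ferretti [CF] completed
the proof by treating the exceptional algebras. For an involution with $\g_1$ irreducible,
Kumar [Ku2] proved that $S$ generates $A^{\g_0}$, and left its nilpotency order as a conjecture.
We know of no earlier result for $m>2$, and of no uniform proof of $S^g=0$ or of $S^{g-1}\ne0$
for $\sigma=1$.

We solve the problem for all $\sigma$. Recall from [Ka, Theorems 8.5--8.7] that
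$$
\hg=\bigoplus_{j\in\ZZ}\g_jt^j\oplus\CC K\oplus\CC D,\qquad
[xt^a,yt^b]=[x,y]t^{a+b}+\frac am\delta_{a,-b}(x,y)K,\qquad D=t\frac{d}{dt},
$$
is an affine Kac-Moody algebra with canonical central element $K$. Its simple roots
$\alpha_0,\dots,\alpha_l$ can be chosen so that the numbers $s_j=\alpha_j(D)$ are nonnegative
integers, the Kac coordinates of $\sigma$. Let $a_{ij}=\alpha_j(\alpha_i^\vee)$ be the Cartan matrix.

\begin{theorem}\label{main}
For every automorphism $\sigma$ of finite order,
$$
A^{\g_0}=\CC[S]/(S^N),
$$
where $N$ is the least value of $c_0+\dots+c_l$ on the nonzero vectors $c\in\ZZ_{\ge0}^{l+1}$
such that $\sum_ic_ia_{ij}\le s_j$ for all $j$.
\end{theorem}

\begin{corollary}\label{symm}
If $\sigma=1$ then $N=g$. If $\sigma$ is an involution, let $\fk_1,\dots,\fk_n$ be the simple
ideals of $\g_0$, let $g_i$ be the dual Coxeter number of $\fk_i$, and let $j_i$ be the Dynkin
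index of $\fk_i$ in $\g$. Then
$$
N=\min\,(g,\ j_1g-g_1+1,\ \dots,\ j_ng-g_n+1).
$$
\end{corollary}

Thus $N=\min(p,q)+1$ for the real, complex and quaternionic Grassmannians of $p$-planes in
$(p+q)$-space (when $\g$ is simple). The other values are as follows, $T_1$ denoting a one-dimensional center.
$$
\begin{array}{c|cccc}
\g&\mathfrak{sl}_n&\mathfrak{sl}_{2n}&\mathfrak{sp}_{2n}&\mathfrak{so}_{2n}\\
\g_0&\mathfrak{so}_n&\mathfrak{sp}_{2n}&\mathfrak{gl}_n&\mathfrak{gl}_n\\ \hline
N&n&n&n+1&n-1
\end{array}
\qquad
\begin{array}{c|ccc}
\g&G_2&F_4&F_4\\
\g_0&A_1A_1&B_4&C_3A_1\\ \hline
N&3&3&6
\end{array}
$$
$$
\begin{array}{c|ccccccccc}
\g&E_6&E_6&E_6&E_6&E_7&E_7&E_7&E_8&E_8\\
\g_0&F_4&D_5T_1&A_5A_1&C_4&E_6T_1&D_6A_1&A_7&E_7A_1&D_8\\ \hline
N&4&5&7&8&7&9&11&13&17
\end{array}
$$

{\bf Remark.} Conjecture 1.3 of [Ku2] predicts that $N$ is the difference of the dual Coxeter
numbers of $\g$ and $\g_0$.\footnote{Statements of [E], [Ku1], [Ku2] are quoted and numbered
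as in the arXiv versions.} This is too small by one for $(E_8,D_8)$. No shift repairs the
prediction: for $(\mathfrak{sl}_n,\mathfrak{so}_n)$, $n\ge5$, the difference is $2$ and $N=n$.

\medskip

The proof also gives new information for $\sigma=1$. Let $C$ be the quotient of $R$ by
$\{X,X\}=\{Y,Y\}=0$ alone, let $E=C^{\g_0}$, and let $L$ be the kernel of $E\to A^{\g_0}$.
For $\sigma=1$, the algebra $E$ has a basis $z_{\mathfrak a}$ labeled by the abelian ideals
$\mathfrak a$ of a Borel subalgebra [EK]. Choose homogeneous generators $P_1,\dots,P_l$ of the
invariant polynomials on $\g$, with $P_1$ quadratic, and view them as symmetric multilinear forms.
Following [E], put
$$
\widehat P_i=P_i(X,Y,\{X,Y\},\dots,\{X,Y\})\in E.
$$
In particular, $\widehat P_1$ is a nonzero multiple of $S$.

\begin{theorem}\label{untw}
Let $\sigma=1$.

(i) The image of $z_{\mathfrak a}$ in $A$ is nonzero if and only if $\dim\mathfrak a<g$.

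(ii) Every homogeneous element of $A$ of positive degree annihilates $S^{g-1}$.

(iii) The elements $\widehat P_1,\dots,\widehat P_l$ generate $E$. They satisfy a relation of
bidegree $(g,g)$ in which $\widehat P_1^{\,g}$ has a nonzero coefficient. The ideal $L$ is
generated by $\widehat P_2,\dots,\widehat P_l$.
\end{theorem}

The three assertions of (iii) are Conjectures 2.3, 2.8 and 2.10 of Etingof [E], who checked them
for the classical types and $G_2$. The first one is essentially contained in [Ku1]
(see Remark 2.9 there).

\medskip

{\bf Remark.} Conjecture 3.1 of [Ku1], proposed as a route to $S^g=0$, amounts to saying that
$z_{\mathfrak a}$ vanishes in $A$ whenever some root of $\mathfrak a$ is orthogonal to the
highest root. Part (i) disproves it: take the upper right $2\times2$ block in $\mathfrak{sl}_5$.

\section{Proof}

As in [EK], we work with a basis of $E$ and describe $L$ through covariants with values in $\g_0$.
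There are two further steps. We find the relations attached to each basis vector, using the
dynamical Weyl group operators (see [EV]) on the Cartan subalgebra of $\hg$. We then show that
these relations are consistent below degree $N$, using an operator $\partial$ with
$\partial S-S\partial=1$. The second step was suggested by the dual graded graphs of Lam and
Shimozono [LS]. No results of [EV], [LS], [Ku1], [Ku2] or [CF] are assumed in this section.

\subsection{Minuscule elements}

Let $\hg=\fn_-\oplus\hh\oplus\fn_+$ be the triangular decomposition, $e_i,f_i$ the Chevalley
generators, and $W$ the Weyl group, with simple reflections $r_i$ and length $\ell$.
Fix $\rho\in\hh^*$ with $\rho(\alpha_i^\vee)=1$ for all $i$. The null root is
$\delta=\sum a_i\alpha_i$, with all $a_i>0$. It vanishes on $(\hh\cap\g_0)\oplus\CC K$, and
$\delta(D)>0$. Put $Q_+=\sum\ZZ_{\ge0}\alpha_i^\vee$ and $\hgt(\sum c_i\alpha_i^\vee)=\sum c_i$.
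The element $K$ is indivisible in the coroot lattice, and $\hgt K=g$, also in the twisted cases
[Ka, \S\S6.1, 6.2]. By definition, $N$ is the least height of a nonzero $c\in Q_+$ such that
$D-c$ is dominant.

The degree of a root $\gamma$ is $\deg\gamma=\gamma(D)$. For $w\in W$ let
$\Phi_w=\{\gamma>0:w^{-1}\gamma<0\}$. The sum of these roots is $\rho-w\rho$.
Call $w$ {\it minuscule} if all roots in $\Phi_w$ have degree $1$. This notion is due to
Peterson for $\sigma=1$ (see [Ko]), and appears in [CMP] for involutions.

For minuscule $v$, write $v\to w$ if $w=vr_i$ and $\deg v\alpha_i=1$. In this case
$\Phi_w=\Phi_v\cup\{v\alpha_i\}$, so $w$ is minuscule, and $w^{-1}D=v^{-1}D-\alpha_i^\vee$.
Conversely, if $w$ is minuscule and $w\alpha_i<0$, then $wr_i$ is minuscule and $wr_i\to w$.
Hence $\hgt(D-w^{-1}D)=\ell(w)$ for minuscule $w$. Call a minuscule element $v$ {\it critical}
if $\deg v\alpha_i\ge2$ for some $i$.

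\begin{lemma}\label{roots}
(a) If $u,w\in W$ and $u\rho-w\rho$ is a root, then for some $i$ this root is $u\alpha_i$
and $w=ur_i$.

(b) If $w$ is minuscule, $w\alpha_i<0$, $w\alpha_j<0$ and $i\ne j$, then $a_{ij}=0$.
\end{lemma}

\begin{proof}
(a) The root $\beta=\rho-u^{-1}w\rho$ is positive. From $|\rho-\beta|^2=|\rho|^2$ we get
$(\beta,\beta)=2(\rho,\beta)>0$. So $\beta$ is real and $\hgt\beta^\vee=1$. Thus $\beta=\alpha_i$
and $u^{-1}w\rho=r_i\rho$.

(b) Let $v=wr_i$. The root $-v\alpha_j=-w\alpha_j+a_{ij}w\alpha_i$ has degree $1-a_{ij}>0$.
It therefore lies in $\Phi_v$, so its degree is $1$.
\end{proof}

\begin{lemma}\label{N}
The least length of a critical element is $N-1$. Moreover, $N$ is the minimum of $g$ and of the
numbers $\hgt\beta^\vee$, where $\beta$ runs over the real roots of degree at least $2$.
\end{lemma}

\begin{proof}
Let $\nu\in WD$, and let $\beta$ be a real root with $\beta(\nu)\ge2$. Then $\mu=\nu-\beta^\vee$
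lies strictly between $\nu$ and $r_\beta\nu$. Since $WD\subset D-Q_+$, we get $W\mu\subset D-Q_+$.
Also $|\mu|^2<|D|^2$, so $D\notin W\mu$. An element $D-c$ of $W\mu$ with $\hgt c$ minimal is
dominant. Hence $N\le\hgt(D-\nu+\beta^\vee)$. Taking $\nu=v^{-1}D$ and a suitable simple $\beta$
gives $N\le\ell(v)+1$ for critical $v$. Taking $\nu=D$ gives $N\le\hgt\beta^\vee$ when
$\deg\beta\ge2$. Finally $N\le g$, as $D-K$ is dominant.

For the opposite inequalities, let $\mu=D-c$ be dominant, with $c\in Q_+$ of height $N$.
Choose a longest minuscule $v$ such that $b=v^{-1}D-\mu$ lies in $Q_+$. Then $b\ne0$, because $D$
is the only dominant element of $WD$. So $\ell(v)<N$. We have
$$
(v^{-1}D,b)=(\mu,b)+(b,b)>0.
$$
Indeed, both terms are nonnegative, and if the second vanishes then $b$ is a positive multiple
of $K$, so the first is positive. Thus $\deg v\alpha_i>0$ for some $\alpha_i^\vee$ occurring in $b$.
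This degree is not $1$, by the maximality of $v$. So $v$ is critical.

If $c-K\in Q_+$ then $N\ge g$. Otherwise write $c=\beta_1^\vee+\dots+\beta_k^\vee$ with
$\beta_i$ positive real roots and $k$ minimal. If $\beta_1(\beta_j^\vee)<0$, then
$\beta_1^\vee+\beta_j^\vee$ is a root of the dual affine root system. It is not a multiple of $K$,
so it is a real coroot, contrary to the minimality of $k$. Hence $\beta_1(c)\ge2$. Therefore
$\deg\beta_1=\beta_1(\mu)+\beta_1(c)\ge2$, and $N\ge\hgt\beta_1^\vee$.
\end{proof}

\subsection{Invariants and covariants}

Let $\hg_j$ be the $j$-eigenspace of $\ad D$. Thus $\hg_0=\g_0\oplus\CC K\oplus\CC D$.
We regard $X$ and $Y$ as taking values in $\hg_1$ and $\hg_{-1}$. Then $\hg_0$ acts
completely reducibly on $R$ and $C$. Put $\fu_\pm=\bigoplus_{j>0}\hg_{\pm j}$.
Let $W_0$ be the Weyl group of $\g_0$, and let $W^1$ be the set of $w$ such that $\Phi_w$ has no
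roots of degree $0$. One has $\ell(uw)=\ell(u)+\ell(w)$ for $u\in W_0$, $w\in W^1$.
For $w\in W^1$, let $V_w$ be the irreducible $\hg_0$-module with highest weight $w\rho-\rho$
and highest vector $\varepsilon_w$. We use two classical results.

\medskip

{\bf The Garland-Lepowsky theorem} [GL]. The homology $H_d(\fu_-)$ is the direct sum of the $V_w$
with $w\in W^1$, $\ell(w)=d$. Each $V_w$ occurs exactly once in $\wedge\fu_-$, and
$\varepsilon_w$ is the exterior product of the root vectors for the roots in $-\Phi_w$.
The Chevalley involution gives the same description of $H_d(\fu_+)$, with $V_w^*$ in place of $V_w$.

\medskip

{\bf Leading coefficients} [PRV]. Let $V$ be an irreducible $\hg_0$-module with highest weight
$\lambda$ and highest vector $\varepsilon$, and let $U$ be a finite dimensional weight module.
A singular vector of $V\otimes U$ has the form $\varepsilon\otimes u$ plus terms whose first
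factor has lower weight, and it is determined by its {\it leading coefficient} $u$.
If $V$ is finite dimensional, a weight vector $u$ is a leading coefficient if and only if
$e_j^{\lambda(\alpha_j^\vee)+1}u=0$ for all simple roots $\alpha_j$ of $\g_0$.

\medskip

The $V_w$ are pairwise non-isomorphic even as $\g_0$-modules. Indeed, an isomorphism would give
$w'\rho=w\rho+k\delta$, and comparing norms gives $k=0$.

We have $C=B_X\otimes B_Y$, where $B_X$ and $B_Y$ are generated by the coordinates of $X$ and
of $Y$. The degree $d$ part of $B_Y$ is dual to the space of cycles in $\wedge^d\hg_{-1}$,
which is the part of $H_d(\fu_-)$ on which $D=-d$. The same applies to $B_X$ and $\fu_+$. So
$$
B_X=\bigoplus_{w\ {\rm minuscule}}V_w,\qquad B_Y=\bigoplus_{w\ {\rm minuscule}}V_w^*,
$$
with the summands labeled by $w$ in degree $\ell(w)$. Let $z_w$ be the component of $e^S\in C$ in
$V_w\otimes V_w^*$. It is nonzero, because $S^d/d!$ is, up to sign, the canonical element of
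$\wedge^d\g_1^*\otimes\wedge^d\g_{-1}^*$, and $V_w$ occurs once in the first factor.
So the $z_w$ form a basis of $E$. We write $E_d$ and $L_d$ for the components of bidegree $(d,d)$,
and identify $V_w\otimes V_w^*$ with ${\rm End}\,V_w$ so that $z_w$ is the identity.

Next, for $k=0,1,2$ we have
$$
(C^{d,d+k}\otimes\g_{-k})^{\g_0}=\bigoplus_{v,w}\Hom_{\hg_0}(V_w,V_v\otimes\g_{-k}t^{-k}),
$$
where $v,w$ are minuscule of lengths $d$, $d+k$. By taking leading coefficients, we see that a
summand vanishes unless $v\rho-w\rho$ is zero or a root of degree $k$.
Lemma \ref{roots}(a) now gives the following.

\begin{itemize}
\item For $k=0$ the space is $M_d=\bigoplus_vM_v$, where $M_v=\Hom_{\hg_0}(V_v,V_v\otimes\g_0)$.
\item For $k=1$ it is $F_d=\bigoplus_vF_v$, where $F_v=\bigoplus_{w:\,v\to w}F_{vw}$ and
$F_{vw}=\Hom_{\hg_0}(V_w,V_v\otimes\hg_{-1})$. Here $\dim F_{vw}\le1$, since real roots have
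multiplicity one.
\item For $k=2$ it is zero.
\end{itemize}

Let $v\to w$. Then $\varepsilon_v$ is a contraction of $\varepsilon_w$ in $\wedge\hg_{-1}$.
So the component $V_v^*\otimes\g_{-1}^*\to V_w^*$ of the product in $B_Y$ is nonzero.
Likewise, the component $V_v\otimes\g_1^*\to V_w$ of the product in $B_X$ is nonzero. It follows that
\begin{equation}\label{yq}
z_vY=\sum_{w:\,v\to w}y_{vw},\qquad (X,y_{vw})=q_{vw}z_w,\qquad Sz_v=\sum_{w:\,v\to w}q_{vw}z_w,
\end{equation}
where $y_{vw}$ is a basis vector of $F_{vw}$ and $q_{vw}\ne0$. For the last assertion, note that
$Sz_v$ is a nonzero multiple of the image, under the two products, of the canonical element of
$(V_v\otimes\g_1^*)\otimes(V_v^*\otimes\g_{-1}^*)$, and that $V_w$ occurs exactly once in
$V_v\otimes\g_1^*$.

By complete reducibility, $A^{\g_0}=E/L$, and $L_{d+1}$ consists of the elements
$(\{X,Y\},\phi)$ with $\phi\in M_d$. That is,
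\begin{equation}\label{L}
L_{d+1}=(X,[Y,M_d]).
\end{equation}
Multiplication by a coordinate of $Y$ affects only the factor $B_Y$, so $[Y,M_v]\subset F_v$.
The theorem will be deduced from the following statement, proved in \S\ref{keysec}.

\begin{proposition}\label{key}
Let $v$ be minuscule. If $v$ is critical, then $[Y,M_v]=F_v$. Otherwise $[Y,M_v]$ is a hyperplane
in $F_v$ which contains neither $z_vY$ nor any of the $y_{vw}$.
\end{proposition}

We also need a derivative. Let $X^a$ be the coordinates of $X$ in a basis of $\g_1$, and let $x^a$
be the dual basis of $\g_{-1}$. For $f\in R$ put
$\nabla f=\sum_a\frac{\partial f}{\partial X^a}\otimes x^a$, using left derivatives.

\begin{lemma}\label{grad}
The operator $\nabla$ induces maps $E_{d+1}\to F_d$. They satisfy
$$
\nabla(Sf)=fY+S\nabla f,\qquad \nabla z_w=\sum_{v:\,v\to w}y_{vw}.
$$
\end{lemma}

\begin{proof}
An invariant in $R$ of bidegree $(d+1,d+1)$ which vanishes in $C$ has the form
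$(\{X,X\},\psi)+(\{Y,Y\},\psi')$, with $\psi\in(R^{d-1,d+1}\otimes\g_{-2})^{\g_0}$.
Its gradient in $C\otimes\g_{-1}$ is a multiple of $[X,\psi]$. But $\psi$ vanishes in
$C\otimes\g_{-2}$, by the case $k=2$ above. So $\nabla$ is well defined on $E$.

The first formula is the Leibniz rule, since $\nabla S=Y$. It gives $\nabla e^S=e^SY$.
As $\nabla$ does not affect the factor $B_Y$, the second formula follows by taking the components
in $B_X\otimes V_w^*\otimes\g_{-1}$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{mainsec}

By Proposition \ref{key}, for each arrow $v\to w$ there is a number $p_{vw}$ such that
\begin{equation}\label{p}
y_{vw}\equiv p_{vw}z_vY \pmod{[Y,M_v]}.
\end{equation}
Pairing with $X$ and using \eqref{yq} and \eqref{L}, we get $q_{vw}z_w=p_{vw}Sz_v$ in $A$.
By induction, $z_w$ is a multiple of $S^{\ell(w)}$ in $A$. So $S$ generates $A^{\g_0}$.

We claim that
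\begin{equation}\label{nonzero}
z_w\ne0\ \text{in } A\quad\text{for every minuscule $w$ with } \ell(w)\le N-1.
\end{equation}
By Lemma \ref{N}, no element $v$ of length $d\le N-2$ is critical. For such $v$ the numbers
$p_{vw}$ are therefore unique and nonzero. Moreover, $F_d=E_dY\oplus[Y,M_d]$, and $f\mapsto fY$ is
injective on $E_d$. So for $d\le N-2$ we may define $\partial:E_{d+1}\to E_d$ by
$$
\nabla f\equiv(\partial f)Y\pmod{[Y,M_d]}.
$$
Since $SM_{d-1}\subset M_d$, Lemma \ref{grad} gives
\begin{equation}\label{heis}
\partial z_w=\sum_{v:\,v\to w}p_{vw}z_v,\qquad \partial(Sz_v)=z_v+S\,\partial z_v
\end{equation}
for $1\le\ell(w)\le N-1$ and $1\le\ell(v)\le N-2$, respectively.

Suppose that $\ell(w)\le N-1$, and that $v=wr_i$ and $v'=wr_j$ are distinct elements with
$v\to w$ and $v'\to w$. By Lemma \ref{roots}(b), $r_i$ and $r_j$ commute. So $u=wr_ir_j$ satisfies
$u\to v$ and $u\to v'$. The element $v^{-1}v'=r_ir_j$ has just two reduced words, so $u$ and $w$
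are the only common neighbors of $v$ and $v'$. Compare the coefficients of $z_{v'}$ in the second
identity of \eqref{heis}, and then exchange $v$ and $v'$. This gives
$$
q_{vw}p_{v'w}=p_{uv}q_{uv'},\qquad q_{v'w}p_{vw}=p_{uv'}q_{uv}.
$$
Dividing one equation by the other, we obtain
$$
\frac{p_{uv}}{q_{uv}}\cdot\frac{p_{vw}}{q_{vw}}=\frac{p_{uv'}}{q_{uv'}}\cdot\frac{p_{v'w}}{q_{v'w}}.
$$
By induction on the length, the rule
$$
\tau(1)=1,\qquad \tau(z_w)=\frac{p_{vw}}{q_{vw}}\,\tau(z_v)\quad(v\to w)
$$
is therefore independent of the choice of $v$. It defines a linear function $\tau$ on
$\bigoplus_{d<N}E_d$ which is nonzero on every $z_w$.

Let $\ell(v)\le N-2$ and $y=\sum_wx_wy_{vw}\in[Y,M_v]$. Then $\sum_wx_wp_{vw}=0$ by \eqref{p}, so
$$
\tau\bigl((X,y)\bigr)=\sum_wx_wq_{vw}\tau(z_w)=\tau(z_v)\sum_wx_wp_{vw}=0.
$$
By \eqref{L}, $\tau$ vanishes on $L_d$ for all $d<N$. This proves \eqref{nonzero}.

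Finally, Lemma \ref{N} provides a critical element $v$ of length $N-1$. In $A$ the element $z_v$
is nonzero and is a multiple of $S^{N-1}$. Hence $S^{N-1}\ne0$. By Proposition \ref{key},
$z_vY\in[Y,M_v]$, so $Sz_v=(X,z_vY)\in L$. Hence $S^N=0$. \qed

\subsection{Proof of Proposition \ref{key}}\label{keysec}

Fix a reduced word $v=r_{i_1}\cdots r_{i_d}$. The roots
$\beta_k=r_{i_d}\cdots r_{i_{k+1}}\alpha_{i_k}$ are the positive roots which $v$ makes negative.
For $x\in\hh^*$ define an operator on $\hh^*$ by
$$
T(x)=\bigl(1+x(\beta_1^\vee)r_{i_1}\bigr)\cdots\bigl(1+x(\beta_d^\vee)r_{i_d}\bigr),
$$
and put $\xi_i=T(\rho)\alpha_i$. Let $J=\{i:v\alpha_i>0\}$.

\begin{lemma}\label{indep}
The $\xi_i$, $i\in J$, are linearly independent, and $\sum_{i\in J}a_i\xi_i$ is a positive
multiple of $\delta$.
\end{lemma}

\begin{proof}
The $k$-th factor of $T(\rho)$ is invertible unless $\beta_k$ is simple, in which case it has
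corank one. So $\dim\ker T(\rho)$ is at most the number of indices outside $J$.

Let $j\notin J$. If $i_d\ne j$, then $r_{i_d}\alpha_j=\alpha_j$ by Lemma \ref{roots}(b), and the
minuscule element $vr_{i_d}$ again makes $\alpha_j$ negative. Repeating this, we find $k$ with
$i_k=j$ such that $r_{i_{k+1}},\dots,r_{i_d}$ all fix $\alpha_j$. The factors of $T(\rho)$ to the
right of the $k$-th one only rescale $\alpha_j$. The $k$-th factor is $1+r_j$, which kills it.

Hence $\ker T(\rho)$ is spanned by the $\alpha_j$, $j\notin J$. This gives the independence.
It also gives $\sum_{i\in J}a_i\xi_i=T(\rho)\delta=\prod_k(1+\hgt\beta_k^\vee)\,\delta$.
\end{proof}

Let $\Delta(\lambda)$ denote the Verma module of $\hg$ with highest weight $\lambda$ and highest
vector $\one$. We extend $\ad$ to an action of $U(\hg)$ on $\hg$.

\begin{lemma}\label{shap}
Let $i\in J$ and $\gamma=v\alpha_i$. There is a nonzero $\Theta\in U(\fn_-)$ of weight $-\gamma$
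with the following properties. The vector $\Theta\one\in\Delta(v\rho-\rho)$ is singular, and the
linear function $h\mapsto\ad(\Theta)h\in\hg_{-\gamma}\cong\CC$ on $\hh$ is a multiple of $\xi_i$.
\end{lemma}

\begin{proof}
Let $H$ be the hyperplane $x(\alpha_i^\vee)=1$ in $\hh^*$. Consider the pairs
$(x,[\Theta])\in H\times\mathbb P(U(\fn_-)_{-\gamma})$ such that $\Theta\one$ is singular in
$\Delta(vx-\rho)$ and the functions $\ad(\Theta)|_{\hh}$ and $T(x)\alpha_i$ are linearly dependent.
They form a Zariski closed set, whose projection to $H$ is closed. Since $\xi_i\ne0$, it suffices
to show that this projection contains $\rho$. We may therefore replace $\rho$ by the points of a
Zariski dense subset of $H$, and we assume that all $x(\alpha_j^\vee)$, $j\ne i$, are large
integers. Then all $x(\beta_k^\vee)$ are large integers, because $\beta_k\ne\alpha_i$.

We use induction over the final segments $u$ of the reduced word. For each of them $u\alpha_i>0$.
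Let $\xi$ be the result of applying the corresponding final factors of $T(x)$ to $\alpha_i$.
We construct a nonzero $\Theta$ of weight $-u\alpha_i$ such that $\Theta\one$ is singular in
$\Delta=\Delta(ux-\rho)$ and $\ad(\Theta)$ vanishes on $\ker\xi$. For $u=1$, take $\Theta=f_i$.

Suppose $\Theta$ is constructed for $u$, and let $r$ be the next letter on the left. Let
$\alpha,e,f$ be the corresponding simple root and generators. Put $n=(ux)(\alpha^\vee)$ and
$n'=n-(u\alpha_i)(\alpha^\vee)$. Both are large integers. The vector $f^n\one$ generates a submodule
$\Delta'\cong\Delta(rux-\rho)$, and $f$ is locally nilpotent on $\Delta/\Delta'$. Since $\Theta\one$
is singular with $\alpha^\vee$-weight $n'-1$, the nonzero vector $f^{n'}\Theta\one$ is singular and
lies in $\Delta'$. Thus
$$
f^{n'}\Theta=\Theta'f^n,
$$
where $\Theta'\ne0$ has weight $-ru\alpha_i$ and defines a singular vector of $\Delta'$.
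It remains to show that $\ad(\Theta')h'=0$ whenever $h'\in\hh$ is killed by $(1+nr)\xi$.
Put $h=(1+nr)h'$. Then $\xi(h)=0$, so $\ad(\Theta)h=0$.

Let $\mathfrak q=\fn_-\oplus\hh\oplus\CC e$. Let $\overline\Delta$ be the quotient
$\mathfrak q$-module of $\Delta$ with basis $f^k\one$, $k\ge0$, obtained by killing all other
weight spaces. Consider
$$
\zeta=\one\otimes h-\alpha(h')\,f\one\otimes e\ \in\ \overline\Delta\otimes\hg .
$$
Using $h=(n+1)h'-n\alpha(h')\alpha^\vee$ and $\alpha(h)=(1-n)\alpha(h')$, we compute
\begin{equation}\label{zeta}
e\zeta=0,\qquad f^n\zeta=(n+1)f^n\one\otimes h'-\alpha(h')\,f^{n+1}\one\otimes e.
\end{equation}
As a $\mathfrak q$-module, $\Delta$ is induced from $\hh\oplus\CC e$. So $\one\mapsto\zeta$ defines
a $\mathfrak q$-homomorphism $\Delta\to\overline\Delta\otimes\hg$, and hence $e\Theta\zeta=0$.
Write $\Theta\zeta=\sum_kf^k\one\otimes b_k$. Then
$$
b_0=\ad(\Theta)h=0,\qquad (k+1)(n-1-k)\,b_{k+1}=-[e,b_k].
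$$
Thus $b_k=0$ for $k<n$. For $k\ge n$ we also have $b_k=0$, since its weight $k\alpha-u\alpha_i$
does not occur in $\hg$ when $n$ is large. So $\Theta\zeta=0$, and therefore $\Theta'f^n\zeta=0$.
By \eqref{zeta}, the coefficient of $f^n\one$ in $\Theta'f^n\zeta$ is $(n+1)\ad(\Theta')h'$.
This completes the induction.
\end{proof}

Split $J$ into $J_0,J_1,J_2$, according to whether $\deg v\alpha_i$ is $0$, $1$, or at least $2$.
Let $\lambda=v\rho-\rho$ and
$$
\widehat M_v=\Hom_{\hg_0}(V_v,V_v\otimes\hg_0)=M_v\oplus\CC z_vK\oplus\CC z_vD.
$$
For $\phi\in\widehat M_v$, let $h_\phi\in\hh$ be the leading coefficient of $\phi(\varepsilon_v)$.

\begin{lemma}\label{formula}
(a) The map $\phi\mapsto h_\phi$ identifies $\widehat M_v$ with the common kernel of the
$\xi_i$, $i\in J_0$.

(b) For $i\in J_1$ we have $\xi_i(D)\ne0$, and for all $\phi\in\widehat M_v$
$$
[Y,\phi]=\sum_{i\in J_1}\frac{\xi_i(h_\phi)}{\xi_i(D)}\,y_{v,vr_i}.
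$$
\end{lemma}

\begin{proof}
(a) By the description of leading coefficients, the image is the common kernel of the simple roots
$\alpha_j$ of degree $0$ with $\lambda(\alpha_j^\vee)=0$. The last condition says that
$v^{-1}\alpha_j$ is simple, so $\alpha_j=v\alpha_i$ with $i\in J_0$. Conversely, let $i\in J_0$.
Then $v\alpha_i$ is a sum of simple roots of degree $0$, and $v^{-1}$ keeps each of them positive.
So $v\alpha_i$ is itself a simple root $\alpha_j$. In Lemma \ref{shap} the element $\Theta$ must
then be proportional to $f_j$. Hence $\xi_i$ is a nonzero multiple of $\alpha_j$.

(b) Let $w=vr_i$, and take $\Theta$ from Lemma \ref{shap}. By the PBW theorem,
$\Theta=\sum_ax^a\theta_a$, where $x^a$ is a basis of $\hg_{-1}$ and $\theta_a\in U(\fn_-\cap\g_0)$.
The vector $\Theta\one$ lies in the $\hg_0$-submodule $\hg_{-1}\otimes\Delta_0$ of $\Delta(\lambda)$,
where $\Delta_0$ is the Verma module of $\hg_0$ with highest weight $\lambda$.

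We claim that its image $\sum_ax^a\otimes\theta_a\varepsilon_v$ in $\hg_{-1}\otimes V_v$ is nonzero.
Otherwise $\Theta\one$ would give a nonzero singular vector of weight $w\rho-\rho$ in
$\hg_{-1}\otimes V$, for some other composition factor $V$ of $\Delta_0$. The highest weight of $V$
is $uv\rho-\rho$ with $1\ne u\in W_0$. Taking the leading coefficient shows that $uv\rho-w\rho$ is a
root of degree $1$, hence a positive root. Lemma \ref{roots}(a) then gives
$\ell(w)=\ell(uv)+1>\ell(v)+1$, a contradiction.

So the embedding $\iota:V_w\to\hg_{-1}\otimes V_v$, which is unique up to a scalar, can be
normalized by $\iota(\varepsilon_w)=\sum_ax^a\otimes\theta_a\varepsilon_v$. It is proportional to
the transpose of the product $\g_{-1}^*\otimes V_v^*\to V_w^*$ in $B_Y$. Hence, up to a nonzero
factor independent of $\phi$, the component of $[Y,\phi]$ in $F_{vw}$ is the composition
$$
V_w\xrightarrow{\ \iota\ }\hg_{-1}\otimes V_v\xrightarrow{1\otimes\phi}
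\hg_{-1}\otimes V_v\otimes\hg_0\longrightarrow V_v\otimes\hg_{-1},
$$
where the last map takes the bracket of the outer factors. This composition sends $\varepsilon_w$ to
$\sum_a(1\otimes\ad x^a)\,\theta_a\phi(\varepsilon_v)$, whose leading coefficient is
$\ad(\Theta)h_\phi$. By Lemma \ref{shap}, the component is therefore
$\kappa\,\xi_i(h_\phi)\,y_{vw}$ with $\kappa$ independent of $\phi$. For $\phi=z_vD$ we have
$h_\phi=D$ and $[Y,\phi]=z_vY$. So $\kappa\,\xi_i(D)=1$.
\end{proof}

We can now finish the proof of Proposition \ref{key}. The subspace $M_v\oplus\CC z_vK$ of
$\widehat M_v$ is defined by $\delta(h_\phi)=0$, and $[Y,z_vK]=0$. By Lemmas \ref{indep} and
\ref{formula}(a), as $\phi$ runs over this subspace, the numbers $t_i=\xi_i(h_\phi)$,
$i\in J_1\cup J_2$, take all values satisfying the single equation
$$
\sum_{i\in J_1\cup J_2}a_it_i=0.
$$
If $v$ is critical, then $J_2$ is nonempty. So the $t_i$, $i\in J_1$, are arbitrary, and
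$[Y,M_v]=F_v$ by Lemma \ref{formula}(b). If $v$ is not critical, the same lemma gives
$$
[Y,M_v]=\Bigl\{\sum_{i\in J_1}x_iy_{v,vr_i}\ :\ \sum_{i\in J_1}a_i\xi_i(D)x_i=0\Bigr\}.
$$
Each coefficient $a_i\xi_i(D)$ is nonzero, so no $y_{vw}$ lies in this subspace. By
Lemma \ref{formula}(a), $\xi_i(D)=0$ for $i\in J_0$. So by Lemma \ref{indep} the sum of the
coefficients is a positive multiple of $\delta(D)$, and $z_vY$ does not lie in the subspace either. \qed

\section{Proof of the consequences}

\subsection{Proof of Corollary \ref{symm}}

We use the second formula for $N$ in Lemma \ref{N}. Let $\beta$ be a real root, and let
$\bar\beta^\vee$ be the component of $\beta^\vee$ in $\g_0$. The bracket of $\hg$ gives
$$
\beta^\vee=\bar\beta^\vee+\frac{\deg\beta}{m}\cdot\frac{(\bar\beta^\vee,\bar\beta^\vee)}2\,K.
$$
Multiplying a root vector of $\beta$ by $t^{-m}$ produces a real root $\beta_0$. The difference
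$\beta^\vee-\beta_0^\vee$ is a positive multiple of $K$ lying in the coroot lattice. So
$\hgt\beta^\vee>g$ whenever $\beta_0>0$. For $m=1$ this applies to all $\beta$ of degree at least
$2$, and $N=g$.

For $m=2$ there remain the roots of degree $2$ with $\beta_0=-\alpha$, where $\alpha$ is a positive
root of some $\fk_i$. Let $\theta_i$ be the highest root of $\fk_i$, and put
$k=|\theta_i|^2/|\alpha|^2\ge1$. Then $\beta^\vee=kj_iK-\alpha^\vee$, and
$$
\hgt\alpha^\vee=\frac{2(\rho,\alpha)}{|\alpha|^2}\le\frac{2(\rho,\theta_i)}{|\alpha|^2}=k(g_i-1).
$$
So $\hgt\beta^\vee\ge k(j_ig-g_i+1)$. For $\alpha=\theta_i$ we have $k=1$ and equality holds.
The least height coming from $\fk_i$ is therefore $j_ig-g_i+1$. \qed

\subsection{Proof of Theorem \ref{untw}}

(i) Peterson's bijection [Ko] matches an abelian ideal $\mathfrak a$ with the minuscule element $w$
for which $\Phi_w$ consists of the roots $\delta-\alpha$, $\alpha$ a root of $\mathfrak a$.
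Then $\ell(w)=\dim\mathfrak a$, and $z_w$ is a nonzero multiple of $z_{\mathfrak a}$. So (i) follows
from \eqref{nonzero} and Theorem \ref{main}, with $N=g$.

(ii) Write $Y=\sum Y^a\otimes x_a$, and let $\mathcal L_a$ be the action of $x_a$ on $R$.
The odd derivation $Q=\sum Y^a\mathcal L_a$ sends the generators of $R$ to coordinates of
$\{X,Y\}$ and $\{Y,Y\}$, up to sign. So $Q(R)$ vanishes in $A$. For $\phi\in(R\otimes\g)^\g$ we have
$(Q\otimes1)\phi=-[Y,\phi]$. Hence $[Y,M_d]$ vanishes in $A\otimes\g$.

Take $v$ critical of length $g-1$. Then $z_vY\in[Y,M_v]$, and $z_v$ is a nonzero multiple of
$S^{g-1}$ in $A$. Thus $S^{g-1}Y=0$. Exchanging the variables gives $S^{g-1}X=0$.

(iii) For the first assertion we follow the idea of [Ku1]. By [Ku1, Theorem 2.7], the algebra
$H^*(\g[t,t^{-1}],\g)$ is generated by the classes of the cocycles
$$
\omega_i(Z)={\rm Res}_{t=0}\,P_i(Z,\{Z,Z\},\dots,\{Z,Z\},dZ),
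$$
where cochains are written as functions of an odd variable $Z\in\Pi\g[t,t^{-1}]$. Substituting
$Z=Xt+Yt^{-1}$ defines an algebra homomorphism $\eta$ from relative cochains to $E$.
Over $C$ we have $\{Z,Z\}=2\{X,Y\}$, so $\eta(\omega_i)$ is a nonzero multiple of $\widehat P_i$.

The transpose of $\eta$ embeds $E^*$ in the relative chain complex
$(\wedge\fu_+\otimes\wedge\fu_-)^\g$. Its image consists of cycles, since
$[\g t,\g t^{-1}]\subset\g$. We show that it contains no nonzero boundary. Filter the complex by
giving $\g t^k$ the weight $|k|$. The associated graded complex has homology
$(H_*(\fu_+)\otimes H_*(\fu_-))^\g$. This vanishes in odd degrees, because the $V_w$, $w\in W^1$,
are pairwise non-isomorphic $\g$-modules.

Suppose that a nonzero element of $E_d^*$, which has weight $2d$, is the boundary of a
$(2d+1)$-chain $b$. Choose $b$ with the least possible top weight. This weight is at least $2d+1$,
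so the top component of $b$ is a cycle in the graded complex, hence a boundary there. Subtracting
a boundary from $b$ then lowers its top weight, a contradiction. Thus $\eta$ induces a surjection
$H^*(\g[t,t^{-1}],\g)\to E$, and the $\widehat P_i$ generate $E$.

Let $L'$ be the ideal generated by $\widehat P_2,\dots,\widehat P_l$. Each of these elements
involves $\{X,Y\}$, so $L'\subset L$. The quotient $E/L'$ is generated by $S$, and $\dim E/L=g$.
So both remaining assertions follow once we show that $S^g\in L'$. For type $C$ they are
contained in [E, Proposition 2.12]. In every other type, $\g$ has a long simple root $\alpha_k$
which is not orthogonal to the highest root.

Put $\nu=r_{\delta-\alpha_k}D=D-K+\alpha_k^\vee$, and let $v\in W^1$ satisfy $v^{-1}D=\nu$.
Applying the letters of a reduced word of $v$ one at a time, we find
$$
\sum_{\gamma\in\Phi_v}\deg\gamma=\hgt(D-\nu)=g-1.
$$
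If $v$ were not minuscule, the longest minuscule initial segment of this word would be critical and
of length less than $g-1$, contrary to Lemma \ref{N}. So $v$ is minuscule of length $g-1$.

The degree of $v\alpha_j$ is $\alpha_j(\nu)=\delta_{j0}+a_{kj}$. This equals $2$ for $j=k$.
It is at most $0$ for all other $j$, since $a_{k0}<0$. Thus no arrow starts at $v$, and \eqref{yq}
gives $Sz_v=0$ already in $E$. On the other hand, $z_v\equiv cS^{g-1}$ modulo $L'$ for some number
$c$, and $c\ne0$ by (i). Hence $S^g\in L'$. \qed

\vskip .1in

\centerline{\bf References}
\vskip .05in

[CDSW] F. Cachazo, M. R. Douglas, N. Seiberg, E. Witten,
Chiral rings and anomalies in supersymmetric gauge theory,
JHEP 12 (2002) 071, hep-th/0211170.

[CF] M. Cederwall, G. Ferretti,
The chiral ring of $D=4$, $\mathcal N=1$ SYM with exceptional gauge groups,
Fortschr. Phys. 72 (2024), no. 5, arXiv:2311.12119.

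[CMP] P. Cellini, P. M\"oseneder Frajria, P. Papi,
Abelian subalgebras in $\ZZ_2$-graded Lie algebras and affine Weyl groups,
Int. Math. Res. Not. 2004, no. 43, 2281--2304.

[E] P. Etingof,
On the Cachazo-Douglas-Seiberg-Witten conjecture for simple Lie algebras, II,
math/0312452.

[EK] P. Etingof, V. Kac,
On the Cachazo-Douglas-Seiberg-Witten conjecture for simple Lie algebras,
math/0305175.

[EV] P. Etingof, A. Varchenko,
Dynamical Weyl groups and applications,
Adv. Math. 167 (2002), 74--127.

[GL] H. Garland, J. Lepowsky,
Lie algebra homology and the Macdonald-Kac formulas,
Invent. Math. 34 (1976), 37--76.

[Ka] V. Kac,
Infinite dimensional Lie algebras, third edition,
Cambridge University Press, 1990.

[Ko] B. Kostant,
The set of abelian ideals of a Borel subalgebra, Cartan decompositions, and discrete series
representations,
Int. Math. Res. Not. 1998, no. 5, 225--252.

[Ku1] S. Kumar,
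On the Cachazo-Douglas-Seiberg-Witten conjecture for simple Lie algebras,
J. Amer. Math. Soc. 21 (2008), 797--808, math/0412201.

[Ku2] S. Kumar,
A generalization of Cachazo-Douglas-Seiberg-Witten conjecture for symmetric spaces,
arXiv:0806.0111.

[LS] T. Lam, M. Shimozono,
Dual graded graphs for Kac-Moody algebras,
Algebra Number Theory 1 (2007), 451--488, math/0702090.

[PRV] K. R. Parthasarathy, R. Ranga Rao, V. S. Varadarajan,
Representations of complex semi-simple Lie groups and Lie algebras,
Ann. of Math. 85 (1967), 383--429.

[W] E. Witten,
Chiral ring of $Sp(N)$ and $SO(N)$ supersymmetric gauge theory in four dimensions,
hep-th/0302194.

\end{document}
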